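\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\scE}{\mathscr{E}}
\newcommand{\scM}{\mathscr{M}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gt}{\mathfrak{t}}
\newcommand{\cl}{\mathrm{class.}}
\newcommand{\ram}{\mathrm{ram}}
\newcommand{\sph}{\mathrm{sph}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\upi}{\underline{\pi}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Max}{Max}

\newtheorem{theorem}{Theorem}
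\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Emerton's eigenvarieties in every cohomological dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\begin{abstract}
Emerton's eigenvariety is the Zariski closure of all classical points in a given
cohomological dimension. Emerton and Hill established its basic properties under
hypotheses on the edge map of a spectral sequence. We prove finiteness, discreteness
of fibres and classicality with no such hypothesis, in every dimension and for every
reductive group which is quasi-split at the chosen prime. We construct the
interpolating coherent sheaf in every dimension for $\GL_d$ over any number field,
and up to the real rank for simple, simply connected groups. We also give a negative
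answer to Hill's question about the edge map.
\end{abstract}

The following notation is fixed for the whole paper.
\begin{itemize}
\item $k$ is a number field with ad\`ele ring $\A=k_\infty\times\A_f$.
\item $\gp$ is a prime of $k$ above $p$, and $L=k_\gp$.
\item $\G/k$ is a connected reductive group, quasi-split over $L$, and $G=\G(L)$.
\item $B=TN$ and $\bar B=T\bar N$ are the $L$-points of opposite Borel subgroups,
and $\delta:T\to\Q^\times$ is the modulus character of $B$.
\item $E/L$ is a finite extension splitting $T$, and $\Delta$ is the set of simple
roots over $E$.
\item $T^+=\{t\in T:|\alpha(t)|\le1\text{ for all }\alpha\in\Delta\}$.
\end{itemize}

\section{Introduction and Statements of Results}

\subsection{Classical points}

Choose a maximal compact subgroup $K_\infty\subset\G(k_\infty)$ and a tame level
$K^\gp\subset\G(\A_f^\gp)$. For an irreducible algebraic representation $W$ of $\G$
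over $E$, with highest weight $\psi_W$ and contragredient $\check W$, put
$$
Y(K_f)=\G(k)\backslash\G(\A)/K_\infty K_f,\qquad
H^n_\cl(K^\gp,W)=\varinjlim_{K_\gp}H^n(Y(K^\gp K_\gp),\mathcal V_W).
$$
The latter is a smooth admissible representation of $G$. It carries a commuting
action of the Hecke algebra $\cH=\cH^\ram\otimes\cH^\sph$ of level $K^\gp$ over $E$.

Let $\hat T$ be the rigid space of locally $L$-analytic characters of $T$.
Differentiation maps it to the dual $\check\gt$ of the Lie algebra of $T$.
By a \emph{point} we mean a pair $x=(\chi,\lambda)$ in
$(\hat T\times\Spec\cH^\sph)(\bar E)$. The point is \emph{locally algebraic} if
$\chi=\theta\psi_W$ with $\theta$ smooth. In that case we write
$$
V^n[x]\subset V^n(x)\subset\big(H^n_\cl(K^\gp,\check W)\otimes\bar E\big)_N
$$
for the $(\theta,\lambda)$-eigenspace and generalized eigenspace in the unnormalized
Jacquet module. We call $x$ \emph{classical in dimension $n$} if $V^n(x)\ne0$.
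Following Emerton \cite{emerton}, the \emph{eigenvariety} $E(n,K^\gp)$ is the rigid
analytic Zariski closure of the set of these points.

For $\alpha\in\Delta$ let $a_\alpha(\chi)=\langle d\chi,\check\alpha\rangle$, and let
$\Delta(\chi)$ be the set of $\alpha$ with $a_\alpha(\chi)\in\Z_{\ge0}$. For such a
root put $s_\alpha\cdot\chi=\chi\alpha^{-a_\alpha(\chi)-1}$. We use Definition 4.4.3
of \cite{emertonJacq} in the following multiplicative form.

\begin{definition}
A character $\chi$ is \emph{bounded} if $|\chi(t)\delta(t)^{-1}|\le1$ for all
$t\in T^+$, the absolute value being that of $\bar E$. A root $\alpha\in\Delta(\chi)$
is \emph{critical} for $\chi$ if $s_\alpha\cdot\chi$ is bounded. A point has
\emph{non-critical slope} if it is locally algebraic and has no critical root.
\end{definition}

\subsection{The theorems of Emerton and Hill}

We are concerned with four assertions.
\begin{itemize}
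\item[(E1)] The projection $E(n,K^\gp)\to\hat T$ is finite.
\item[(E2)] The fibres of $E(n,K^\gp)\to\check\gt$ are discrete.
\item[(E3)] Every point of $E(n,K^\gp)$ of non-critical slope is classical in
dimension $n$.
\item[(E4)] There is a coherent sheaf of $\cH^\ram$-modules on $E(n,K^\gp)$ whose
fibre at each classical point $x$ of non-critical slope is dual to $V^n[x]$.
\end{itemize}
Emerton (Theorem 0.7 of \cite{emerton}) proved these on the assumption that the edge
map to completed cohomology
\begin{equation}\label{edge}
H^n_\cl(K^\gp,W)\to
\Hom_{\mathfrak g}\big(\check W,\tilde H^n(K^\gp,E)_{\mathrm{loc.an.}}\big)
\end{equation}
is always bijective.

Hill \cite{hill} studied this assumption for simple, simply connected groups, and
proved it for $n=1$. He introduced a \emph{weak Emerton criterion}, in which
(\ref{edge}) must still be injective, but may have a finite dimensional trivial
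cokernel when $W$ is trivial. He verified the weak criterion for $n=2$ when the
congruence kernel is finite. From it he deduced (E1), (E2) and a form of (E3), and
under further hypotheses (E4). He asked whether the weak criterion always holds when
$n$ is the real rank $m=\sum_{v|\infty}\mathrm{rank}_{k_v}\G$.

\subsection{Main Results}

\begin{theorem}\label{main}
Assertions {\rm(E1)}, {\rm(E2)} and {\rm(E3)} hold for every $\G$, every $K^\gp$ and
every $n$.
\end{theorem}

The next two theorems concern (E4).

\begin{theorem}\label{sheaf}
Let $\G$, $K^\gp$ and $n$ be arbitrary.
\begin{itemize}
\item[(a)] There is a coherent sheaf $\scM_n$ of $\cH^\ram$-modules on $E(n,K^\gp)$
whose fibre is dual to $V^n[x]$ at each point $x$ of non-critical slope which is not
classical in dimension $n-1$.
\item[(b)] There are closed subspaces
$E(n,K^\gp)=Z_0\supset\dots\supset Z_s=\emptyset$, each nowhere dense in the previous
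one, and coherent sheaves of $\cH^\ram$-modules on the $Z_i$, such that the $i$-th
sheaf has fibre dual to $V^n[x]$ at every $x\in Z_i\setminus Z_{i+1}$ of non-critical
slope.
\end{itemize}
\end{theorem}

\begin{corollary}\label{rank}
If $\G$ is simple and simply connected, of real rank $m$, then {\rm(E1)--(E4)} hold
for all $n\le m$.
\end{corollary}

\begin{theorem}\label{GL}
If $\G=\GL_d/k$ then {\rm(E1)--(E4)} hold for every $n$.
\end{theorem}

This leaves one case unsettled. For a general group, when points of non-critical
slope are classical in both dimensions $n-1$ and $n$, we prove (E4) only in the
stratified form of Theorem \ref{sheaf}(b).

By (E2), the dimension of $E(n,K^\gp)$ is at most the absolute rank of $\G$. The
following shows that this bound is attained even at points of critical slope. We call
$W$ \emph{regular} if $a_\alpha(\psi_W)>0$ for all $\alpha\in\Delta$.

\begin{theorem}\label{dimension}
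Let $\G/\Q$ be semi-simple and anisotropic. Assume that $\G(\R)$ has a discrete
series, and let $2q$ be the dimension of $Y(K_f)$. Then every classical point with
$W$ regular, whatever its slope, lies on an irreducible component of $E(q,K^p)$ whose
dimension is the absolute rank of $\G$.
\end{theorem}

Finally, the answer to Hill's question is negative. In particular Corollary
\ref{rank} could not have been obtained from the weak criterion.

\begin{theorem}\label{failure}
For trivial $W$, the edge map (\ref{edge}) in dimension $m$ fails to be injective in
each of the following cases:
\begin{itemize}
\item[(a)] $\G=\mathrm{Res}_{\Q(\sqrt{-3})/\Q}\SL_4$ and $p=3$, where $m=3$;
\item[(b)] $\G=\SL_d/\Q$ with $d=6$ or $d\ge42$, and $p$ an odd regular prime;
\item[(c)] $\G=\SL_d/\Q$, with $p$ any odd prime and $d$ large in terms of $p$.
\end{itemize}
\end{theorem}

\subsection{Some History}

Ash and Stevens \cite{ashstevens}, Urban \cite{urban} and Hansen \cite{hansen}
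constructed eigenvarieties from overconvergent cohomology, and Fu \cite{fu} gave a
derived version of Emerton's construction. None of these needs the edge map. In their
settings, the control theorems for overconvergent cohomology give (E1) and (E2) for
the closure of the classical points \emph{of non-critical slope}. They do not show
that a classical point of critical slope lies on these spaces, still less that it
does so in its own cohomological dimension. They therefore do not control
$E(n,K^\gp)$. For Shimura varieties there are recent vanishing theorems for completed
cohomology, due to Lan and Pan \cite{lanpan} in sufficiently regular weight, with
refinements by Pan \cite{pan} in the Hilbert case.

Our tools in \S\ref{homology} are adapted from \cite{ashstevens,urban,hansen}.
Partially classical coefficients appear in the work of Loeffler \cite{loeffler} and
of Barrera Salazar and Williams \cite{BW}, and the latter prove control theorems one
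root at a time. The new step in Theorem \ref{main} is to take the union of
\emph{all} the partially classical loci in dimension $n$. This infinite union
contains every classical point, and over each affinoid of $\hat T$ it reduces to a
finite union.

Theorem \ref{GL} combines Franke's work \cite{franke} with Theorem \ref{main} applied
to boundary strata. Lemma \ref{cuspidal} is analogous to the small slope vanishing
theorems of Boxer and Pilloni \cite{BP}, and Lemma \ref{length} is an estimate of the
kind found by Li and Schwermer \cite{lischwermer}. For points of non-critical slope,
Theorem \ref{dimension} is due to Urban, whose use of Euler characteristics we
follow. The inequality (\ref{monotone}), which handles the remaining points, has an
analogue for definite unitary groups in \cite{BHS}. Theorem \ref{failure} is a short
deduction from known results. The fact that Borel classes can vanish in completed
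cohomology is implicit in Calegari's paper \cite{calegari}.

\section{Some Homology Theories}\label{homology}

For use in \S\ref{GLproof} we work a little more generally. If $\PP\subset\G$ is a
parabolic $k$-subgroup, possibly $\G$ itself, let $\PP(k)^+$ be the intersection of
$\PP(k)$ with the identity component of $\PP(k_\infty)$. In
\S\S\ref{homology}--\ref{sheafproof} we let $\Lambda$ be either $\G(k)$ or some
$\PP(k)^+$, and we define classical points using the spaces
$\Lambda\backslash\G(\A)/K_\infty K_f$. Taking $\Lambda=\G(k)^+$ amounts to replacing
$K_\infty$ by its identity component.

\subsection{Coefficient modules}

Choose a split model over $\cO_E$ of $\G_E$, its Borel subgroup and its torus. Let
$\varpi$ be a uniformizer of $E$, and let
$\mathbf G_s=\bar{\mathbf N}_s\mathbf T_s\mathbf N_s$ be the affinoid principal
congruence subgroup of level $\varpi^s$. Fix $e\ge1$ large enough that
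$J=G\cap\mathbf G_e(E)$ is torsion-free. As the big cell is defined over $L$, we have
an Iwahori decomposition $J=\bar N_0T_0N_0$. For $t\in T^+$,
$$
J\cap tJt^{-1}=\bar N_0T_0\,(tN_0t^{-1}),\qquad [N_0:tN_0t^{-1}]=\delta(t)^{-1}.
$$
With $J$ fixed, we shall extend the coefficient field $E$ whenever convenient.

Fix $z\in T$ with $|\alpha(z)|<1$ for all $\alpha\in\Delta$. Put
$\mathbf D_r=z^r\mathbf N_ez^{-r}$ and $N_r=z^rN_0z^{-r}$. Let $A^r$ be the ring of
rigid functions on the disjoint union of the polydiscs $\mathbf D_r\nu$, for
$\nu\in N_r\backslash N_0$. Such a function is determined by its values on $N_0$.

Let $R$ be a reduced affinoid $E$-algebra with its supremum norm, let
$\chi\in\hat T(R)$, and write $\chi'=\chi\delta^{-1}$. The group $G$ acts by right
translation on
$$
\Ind(\chi)=\{f:G\to R\text{ locally $L$-analytic}:
f(\bar\nu tg)=\chi'(t)f(g)\text{ for }\bar\nu\in\bar N,\ t\in T\}.
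$$
We regard $A_\chi=A^r\hat\otimes_ER$ as a space of functions in $\Ind(\chi)$
supported on $\bar BN_0=\bar BJ$. For $t\in T^+$, let $\phi_tf$ be $t^{-1}f$
multiplied by the characteristic function of $\bar BJ$. Thus
\begin{equation}\label{phi}
(\phi_tf)(\nu)=\chi'(t)^{-1}f(t\nu t^{-1})\quad(\nu\in N_0),\qquad
\phi_t\,j=(t^{-1}jt)\,\phi_t\quad(j\in J\cap tJt^{-1}).
\end{equation}
We always take $r$ so large that $\exp(d\chi\circ\log)$ converges on
$\mathbf T_{e+r}$, has norm $1$, and agrees with $\chi$ on
$T\cap\mathbf T_{e+r}(E)$.

\begin{lemma}\label{modules}
\begin{itemize}
\item[(a)] $J$ acts on $A_\chi$ by isometries.
\item[(b)] $\phi_t$ preserves $A_\chi$ and has norm at most $|\chi'(t)^{-1}|$. The
operator $\phi_z$ is compact, and maps $A^{r+1}\hat\otimes R$ into
$A^r\hat\otimes R$.
\item[(c)] Suppose $a=a_\alpha(\chi)\in\Z_{\ge0}$, and let $\partial_\alpha$ be
differentiation on the left by a root vector $X_\alpha$. Then
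$\Theta_\alpha=\partial_\alpha^{a+1}$ is a continuous map
$A_\chi\to A_{s_\alpha\cdot\chi}$ commuting with $J$ and with the $\phi_t$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) It is enough to show that $y\mapsto f(yj)$ is analytic on $\mathbf D_r$, of norm
at most $\|f\|$, for each $j=\bar\nu t\nu\in J$. The element $z^{-r}\bar\nu z^r$ lies
in $\mathbf G_{e+r}$, which is normalized by $\mathbf N_e$. Hence the big cell
decomposition of $y\bar\nu$ has the form $\bar\nu(y)t(y)y'(y)$, with rigid maps
$t(\cdot):\mathbf D_r\to\mathbf T_{e+r}$ and $y':\mathbf D_r\to\mathbf D_r$. The
claim follows from $f(yj)=\chi'(t(y)t)f(t^{-1}y'(y)t\nu)$.

(b) This follows from (\ref{phi}) and the compactness of the restriction map
$A^r\to A^{r+1}$.

(c) For the left regular action, $f$ is a lowest weight vector of weight $-d\chi$. By
the $\mathfrak{sl}_2$ relations, $X_\alpha^{a+1}f$ is again killed by every negative
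simple root vector, so it lies in $\Ind(\chi\alpha^{-a-1})$. Left differentiation
commutes with right translation and with restriction to open sets. On $N_0$ it is
given by an algebraic vector field, which acts continuously on $A^r$.
\end{proof}

For $I\subset\Delta(\chi)$ we define
$$
A^I_\chi=\bigcap_{\alpha\in I}\ker\Theta_\alpha\subset A_\chi .
$$
The set $I$ need not be Galois stable. As an operator on $A^r\hat\otimes R$, the map
$\Theta_\alpha$ depends only on the integer $a_\alpha(\chi)$. Hence $A_\chi^I$ is the
completed tensor product of $R$ with a closed subspace of $A^r$. In particular it is
potentially orthonormalizable, its formation commutes with base change in $R$, and
$\phi_z$ is compact on it.

\subsection{Homology}

Let $X=\G(k_\infty)/K_\infty$, and form the complex of $\Lambda$-coinvariants
$$
\cC=\big(\mathrm{Sing}_\bullet(X)\otimes\Z[\G(\A_f)/K^\gp]\big)_\Lambda .
$$
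It has commuting right actions of $G$ and of the Hecke operators. If $M$ is one of
the modules $A^I_\chi$, or a quotient of two of them, we put
$H_n(M)=H_n(\cC\otimes_{\Z[J]}M)$. By (\ref{phi}), the formula
$$
U_t(c\otimes f)=\sum_{\nu\in N_0/tN_0t^{-1}}c\nu t\otimes\phi_t(\nu^{-1}f)
$$
defines an action of the monoid $T^+$, which is trivial on $T_0$. Thus $H_n(M)$ is a
module over the commutative ring $\cU=\cH^\sph[U_t:t\in T^+]$, and $\cH^\ram$ acts on
it too. By Lemma \ref{modules}(b), it becomes independent of $r$ once $U_z$ is
inverted.

For a point $x=(\chi,\lambda)$, let $H_n(M)_x$ be the localization of
$H_n(M)\otimes\bar E$ at the ideal generated by the elements $U_t-1$ and
$h-\lambda(h)$, for $h\in\cH^\sph$. This does not depend on $r$.

As a complex of $J$-modules, $\cC$ is a finite sum of complexes
$\mathrm{Sing}_\bullet(X)\otimes_{\Z[\Gamma]}\Z[J]$. Each $\Gamma$ is arithmetic, and
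is torsion-free because it embeds in $J$. Since $X$ is contractible, \S11.1 of
\cite{borelserre} shows that $\cC$ is homotopy equivalent to a bounded complex $F$ of
finite free $\Z[J]$-modules. Fix such an equivalence. It transports $U_t$ to a chain
endomorphism $u_t$ of $F\otimes_JM$, whose matrix entries are $\Z$-linear
combinations of operators $j\phi_tj'$ with $j,j'\in J$. Therefore
\begin{equation}\label{norm}
\|u_t\|\le|\chi'(t)^{-1}|,\qquad\text{and $u_t$ is compact for }t\in zT^+.
\end{equation}
In particular $H_n(M)_x$ is finite dimensional.

\subsection{Two comparison results}

\begin{proposition}\label{control}
Let $x=(\chi,\lambda)$ be a point and let $I\cup\{\alpha\}\subset\Delta(\chi)$. If
$\alpha$ is not critical for $\chi$, then
$H_n(A_\chi^{I\cup\{\alpha\}})_x\to H_n(A^I_\chi)_x$ is an isomorphism for all $n$.
\end{proposition}

\begin{proof}
The quotient $M=A_\chi^I/A_\chi^{I\cup\{\alpha\}}$ injects into
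$A_{s_\alpha\cdot\chi}$ by $\Theta_\alpha$. Choose $t\in T^+$ with
$|(s_\alpha\cdot\chi)'(t)|>1$. Replacing $t$ by $t^iz$ for large $i$, we may assume
that $t\in zT^+$. By (\ref{norm}), $1-u_t$ is injective on
$F\otimes_JA_{s_\alpha\cdot\chi}$, and hence on $F\otimes_JM$. On the latter $u_t$ is
compact, so $1-u_t$ is bijective. Thus $H_\bullet(M)_x=0$.
\end{proof}

\begin{proposition}\label{classical}
If $x=(\theta\psi_W,\lambda)$ is locally algebraic, then $H_n(A^\Delta_\chi)_x$ is
dual to $V^n(x)$ as an $\cH$-module, and $U_t$ corresponds to $\theta(t)^{-1}t$.
\end{proposition}

\begin{proof}
Let $\mathfrak n$ be the Lie algebra of $N$ over $E$. On a polydisc $\mathbf D_r\nu$,
a solution of the equations $\Theta_\alpha f=0$ is determined by its Taylor
expansion. This is a linear form on
$U(\mathfrak n)/\sum_\alpha U(\mathfrak n)X_\alpha^{a_\alpha+1}\cong\check W$. The
algebraic induction of $\psi_W$ from $\bar B$ is $W$, and supplies $\dim W$
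independent solutions. Hence $A^\Delta_\chi=W\otimes S$, where $S\subset A_\theta$
consists of the functions which are constant on each coset $N_r\nu$.

Put $V=H^n_\cl(K^\gp,\check W)$. Since $\Hom_J(S,-)$ is exact on smooth
representations, the dual of $H_n(W\otimes S)$ is the finite dimensional space
$\Hom_J(S,V)$. On it we have
$$
(U_t\eta)(f)=\sum_{\nu\in N_0/tN_0t^{-1}}\nu t\,\eta(\phi_t\nu^{-1}f).
$$
Let $f_0\in S$ be equal to $1$ on $N_0$, and let $f_r=z^rf_0$, which is supported on
$\bar BN_r$. Sending $\eta$ to the class of $\eta(f_0)$ gives an $\cH$-linear map
$$
\beta:\Hom_J(S,V)\to(V_N)^{T_0=\theta},\qquad\beta\,U_t=\theta(t)^{-1}t\,\beta .
$$
It remains to show that $\beta$ is surjective and that $U_z$ is nilpotent on its
kernel.

The representation $S$ is induced from the line spanned by $f_r$, on which
$\bar N_0T_0N_r$ acts through $\theta$. So $\eta\mapsto v=z^{-r}\eta(f_r)$ identifies
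$\Hom_J(S,V)$ with the space of vectors fixed by $z^{-r}\bar N_0z^r$ and $N_0$ on
which $T_0$ acts by $\theta$. By Jacquet's lemma (Theorem 3.3.3 of \cite{casselman})
this space maps onto $(V_N)^{T_0=\theta}$. Since
$f_0=\theta'(z)^{-r}\sum_{\nu\in N_0/N_r}\nu f_r$, the class $\beta(\eta)$ is that of
$\theta(z)^{-r}z^rv$. Hence $\beta$ is surjective.

If $\beta(\eta)=0$, then the average of $\eta(f_0)$ over $z^{-s}N_0z^s$ vanishes for
large $s$. This says that $(U_z^s\eta)(f_0)=0$. Then
$(U_z^{r+s}\eta)(f_r)=z^r(U_z^s\eta)(f_0)=0$, and so $U_z^{r+s}\eta=0$.
\end{proof}

\subsection{Families}

Let $\chi\in\hat T(R)$ and $I\subset\Delta(\chi)$, and write $C=F\otimes_JA^I_\chi$.
We call $R$ \emph{small} if there are a polynomial $Q^*\in R[X]$ and a $u_z$-stable
decomposition of complexes $C=P\oplus P'$ such that:
\begin{itemize}
\item $P$ is finite projective over $R$ and is killed by $Q^*(u_z)$;
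\item $Q^*(u_z)$ and $1-u_z$ are invertible on $P'$.
\end{itemize}
Such a decomposition is preserved by base change.

\begin{lemma}\label{small}
$\Max R$ has a finite cover by small affinoids.
\end{lemma}

\begin{proof}
Let $f=\sum f_iX^i=\det(1-Xu_z\,|\bigoplus_j C_j)$. At a given Berkovich point,
choose $\gamma>1$ in $|\bar E^\times|$ such that one of the numbers $|f_i|\gamma^i$
is strictly larger than all the others. As $f$ is entire, this amounts to finitely
many strict inequalities, so it persists on an affinoid neighbourhood. There
Weierstrass preparation gives $f=Qg$, where $Q$ is a polynomial with $Q(0)=1$ and
unit leading coefficient, the zeros of $Q$ satisfy $|X|<\gamma$, and $g$ has no zero
with $|X|\le\gamma$. Thus $g$ is coprime to $Q$ and to $1-X$. The Riesz theory in
\S3 of \cite{buzzard} gives the decomposition, with $Q^*(X)=X^{\deg Q}Q(1/X)$.
Finitely many such neighbourhoods suffice, because the Berkovich space is compact.
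\end{proof}

Suppose $R$ is small. The elements of $\cU$ commute with $Q^*(u_z)$ up to homotopy,
so their components between $P$ and $P'$ are null-homotopic. Hence $\cU\otimes R$
acts on $P$ in the homotopy category, through a finite $R$-algebra $\cU_P$. For an
$R$-module $M$, the group $H_n(P\otimes_RM)$ is a $\cU$-linear summand of
$H_n(C\otimes_RM)$, and $1-U_z$ is invertible on the complement.

\begin{lemma}\label{semicont}
Let $\gm$ be a maximal ideal of $\cU_P$, and let $\kappa$ be the residue field of
$\gm\cap R$.
\begin{itemize}
\item[(a)] If $H_n(P\otimes\kappa)_\gm=0$, then $H_n(P\otimes M)_\gm=0$ for every
finite $R$-module $M$.
\item[(b)] The set of $\gm$ with $H_n(P\otimes\kappa)_\gm\ne0$ is Zariski closed.
\item[(c)] If $H_{n-1}(P\otimes\kappa)_\gm=0$, or if every $H_j(P)_\gm$ is flat over
$R$, then $H_n(P)_\gm\otimes_R\kappa=H_n(P\otimes\kappa)_\gm$.
\end{itemize}
\end{lemma}

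\begin{proof}
These are the usual base change arguments, with the action of $\cU_P$ carried along.

(a) By d\'evissage and Noetherian induction we may assume that $M=R/\mathfrak q$ for
a prime $\mathfrak q$ strictly contained in $\gm\cap R$, and that the result holds
for proper quotients of $M$. Take $f\in\gm\cap R$ outside $\mathfrak q$. Then
$H_n(P\otimes M)_\gm/f$ injects into $H_n(P\otimes M/f)_\gm=0$, and Nakayama's lemma
applies.

(b) Let $M_0$ be the cokernel of $P_{n-1}^\vee\to P_n^\vee$. The module of $n$-cycles
of $P\otimes M$ is $\Hom_R(M_0,M)$. So every class in $H_n(P\otimes M)$ comes from
$H_n(P\otimes M_0)$ under some map $M_0\to M$, and the induced maps on homology are
$\cU_P$-linear. Together with (a), this shows that our set is the support of the
finite $\cU_P$-module $H_n(P\otimes M_0)$.

(c) In the first case $M\mapsto H_n(P\otimes M)_\gm$ is right exact by (a). In the
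second case, localize the K\"unneth spectral sequence at $\gm$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

Let $\Omega=\Max R$ be a reduced affinoid, locally closed in $\hat T$. Call a set of
points above $\Omega$ \emph{analytic} if it is the set of $\bar E$-points of a
quotient of $R\otimes\cH^\sph$ which is finite over $R$. A finite union of analytic
sets is analytic. The quotient may be taken reduced, and it is then unique and
compatible with passage to affinoid subdomains. Hence analyticity can be checked on a
finite affinoid cover. Moreover a set which is analytic above every affinoid open of
$\hat T$ defines a closed subspace of $\hat T\times\Spec\cH^\sph$, finite over
$\hat T$.

For $I\subset\Delta$ and $a\in\Z_{\ge0}^I$, define
$$
\scE_{I,a}=\{x=(\chi,\lambda):a_\alpha(\chi)=a_\alpha\text{ for }\alpha\in I,\
H_n(A_\chi^I)_x\ne0\},\qquad\scE=\bigcup_{I,a}\scE_{I,a}.
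$$
Fix an affinoid open $\Omega\subset\hat T$, and choose $c>0$ with $|\chi'(z)|\ge c$
on $\Omega$.

\medskip\emph{Step 1. Each $\scE_{I,a}$ is analytic above $\Omega$.}
Cover the reduced closed subspace of $\Omega$ on which $a_\alpha(\chi)=a_\alpha$ for
$\alpha\in I$ by finitely many small affinoids. Above each of them, $\scE_{I,a}$ is
the closed set of Lemma \ref{semicont}(b) intersected with the locus where all $U_t$
equal $1$. The quotient of $\cU_P$ by the elements $U_t-1$ is a finite quotient of
$R\otimes\cH^\sph$, so the claim follows.

\medskip\emph{Step 2. Above $\Omega$, finitely many of the $\scE_{I,a}$ cover $\scE$.}
If $\alpha$ is critical for $\chi\in\Omega$, then
$$
c\le|\chi'(z)|\le|\alpha(z)|^{a_\alpha(\chi)+1}.
$$
So $a_\alpha(\chi)$ is at most a constant depending only on $\Omega$. Let
$x\in\scE_{I,a}$ lie above $\Omega$, and let $I'\subset I$ be the set of roots in $I$
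which are critical for $\chi$. Removing the other roots one at a time, Proposition
\ref{control} gives
$$
H_n(A_\chi^{I'})_x=H_n(A^I_\chi)_x\ne0.
$$
Thus $x\in\scE_{I',a|_{I'}}$, and there are only finitely many possibilities for
$(I',a|_{I'})$.

\medskip\emph{Step 3. Proof of {\rm(E1)} and {\rm(E3)}.}
By Steps 1 and 2, $\scE$ is a closed subspace of $\hat T\times\Spec\cH^\sph$, finite
over $\hat T$. By Proposition \ref{classical} it contains every classical point of
dimension $n$. Hence it contains $E(n,K^\gp)$ as a closed subspace, which proves
(E1). If $x\in\scE_{I,a}$ has non-critical slope, then Propositions \ref{control} and
\ref{classical} show that $V^n(x)$ is dual to $H_n(A_\chi^I)_x\ne0$. This proves
(E3).

\medskip\emph{Step 4. Proof of {\rm(E2)}.}
By Step 2, it suffices to show that $\scE_{I,a}$ has only finitely many points above
$\Omega$ with a given value of $d\chi$. The characters in question all agree on one
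open subgroup of $T$, so we may assume that they have the same restriction to $T_0$.
Then the $J$-module $A^I_\chi$ and the operators $\chi'(t)U_t$ do not depend on
$\chi$. Each of our points gives a system of eigenvalues $(\chi',\lambda)$ for these
operators and $\cH^\sph$ on $H_n(A_\chi^I)\otimes\bar E$, with $|\chi'(z)|\ge c$.
This system determines the point, since $T^+$ generates $T$. As $\chi'(z)u_z$ is
compact, there are only finitely many such systems.
\qed

\section{Proof of Theorem \ref{sheaf}}\label{sheafproof}

Let $Z$ be a reduced closed subspace of $E(n,K^\gp)$. An affinoid open
$\Max R\subset Z$ carries a tautological pair $(\chi_R,\lambda_R)$. Let
$\mathfrak a\subset\cU\otimes R$ be the ideal generated by the elements $U_t-1$ and
$h-\lambda_R(h)$. Take $I=\emptyset$ and suppose that $R$ is small. Then
$$
H_n(A_{\chi_R})/\mathfrak a=H_n(P)/\mathfrak a .
$$
The left side is independent of $r$ and $P$, and has an action of $\cH^\ram$. The
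right side is finite over $R$, and commutes with the flat base change to an affinoid
subdomain. By Lemma \ref{small} these modules glue to a coherent sheaf $\scM_{n,Z}$
of $\cH^\ram$-modules on $Z$.

Let $x=(\chi,\lambda)\in\Max R$ have non-critical slope, and let
$\gm\supset\mathfrak a$ be the corresponding maximal ideal. The fibre of $\scM_{n,Z}$
at $x$ is $H_n(P)/\gm$. By Propositions \ref{control} and \ref{classical},
$H_j(P\otimes\kappa)_\gm$ becomes the dual of $V^j(x)$ over $\bar E$, for every $j$.
So whenever Lemma \ref{semicont}(c) applies, the fibre is $V^n(x)^\vee/\gm$, which is
the dual of $V^n[x]$.

The first case of that lemma proves part (a), with $\scM_n=\scM_{n,E(n,K^\gp)}$.

For part (b), let $Z'$ be the set of points of $Z$ at which some $H_j(P)_\gm$ is not
flat over $R$. The module $H_j(P)_\gm=H_j(A_{\chi_R})_\gm$ does not depend on $P$. By
the local criterion for flatness, the condition is unchanged on shrinking $\Max R$.
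The flat locus in $\Spec\cU_P$ is open, so $Z'$ is Zariski closed. It is nowhere
dense, since a finite module over the reduced ring $R$ is locally free on a dense
open set. Outside $Z'$ the second case of Lemma \ref{semicont}(c) applies. We put
$Z_{i+1}=Z_i'$ and use the sheaves $\scM_{n,Z_i}$. The chain terminates, because
$Z_0$ is finite dimensional.
\qed

\begin{proof}[Proof of Corollary \ref{rank}]
In dimensions less than $m$ the cohomology is given by constants (see \S1.3 of
\cite{hill}, and \cite{borelwallach,lisun}). That is, it vanishes for non-trivial
$W$, and $\G(\A_f)$ acts trivially on it for trivial $W$. So a classical point in
dimension $n-1$ has $\chi=1$. For $t\in T^+$ and $\alpha\in\Delta$,
$$
|\delta(t)^{-1}|=\prod_{\beta>0}|\beta(t)|^{[L:\Q_p]}\le|\alpha(t)|,
$$
so every simple root is critical for $\chi=1$. Theorem \ref{sheaf}(a) therefore gives
(E4).
\end{proof}

\section{Proof of Theorem \ref{GL}}\label{GLproof}

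Let $\G=\GL_d/k$, with $B$ upper triangular. We shall show that a point of
non-critical slope is classical in an interval of dimensions, and that the lower end
of this interval is unchanged by specialization. The required sheaf can then be
assembled from those of Theorem \ref{sheaf}(a).

\subsection{Automorphic input}

Identify $\bar E$ with $\C$. We let $\tau$ run over the embeddings $k\to\bar E$, and
write $\tau_0$ for the given one. The infinitesimal character of $W$ is the family
$h=(h_\tau)$, where $h_{\tau_0}=\psi_W+\rho$ and $h_\tau=\rho$ otherwise. We view
$h_\tau$ as a set $\{h_{\tau,1}>\dots>h_{\tau,d}\}$. We shall also allow any family
$h$ of $d$-element subsets of one coset of $\Z$ in $\frac12\Z$.

A \emph{datum} for $h$ is a sequence $\upi=(\pi_1,\dots,\pi_s)$ with the following
properties. Each $\pi_i$ is the twist of a unitary discrete automorphic
representation of $\GL_{d_i}(\A)$ by $|\det|^{c_i}$, with $c_i\in\R$. For each $\tau$
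the infinitesimal characters $h_\tau(\pi_i)$ partition $h_\tau$. The datum is
\emph{dominant} if $c_1\ge\dots\ge c_s$, and \emph{cuspidal} if every $\pi_i$ is
cuspidal. Let $\Pi(\upi)$ be the representation of $\G(\A_f)$ obtained from it by
normalized induction. We put
\begin{gather*}
\ell(\upi)=\#\{(\tau,a,a'):a\in h_\tau(\pi_i),\ a'\in h_\tau(\pi_j),\ i<j,\ a>a'\},\\
b(d)=r_1\lfloor d^2/4\rfloor+r_2\tbinom d2,\qquad
\deg\upi=\ell(\upi)+\sum_ib(d_i),
\end{gather*}
where $(r_1,r_2)$ is the signature of $k$. We use two known results.

\begin{itemize}
\item[(F1)] (Franke, Theorems 18 and 19 of \cite{franke}.) There is a spectral
sequence of $\G(\A_f)$-modules converging to the cohomology with coefficients in
$\check W$. Its first page has one summand for each datum up to reordering, and each
summand lies in a single filtration degree. If $\upi$ is a dominant ordering, the
summand is $\Pi(\upi)$ tensored with a finite dimensional graded vector space. When
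$\upi$ is cuspidal, the Poincar\'e polynomial of this space has the form
$$
\epsilon X^{\deg\upi}(1+X)^l,\qquad\epsilon,l\in\Z_{\ge0},
$$
by Lemme 3.14 of \cite{clozel}. The same holds for $\G(k)^+$, and for coefficients
which are non-trivial at several embeddings. For $\G(k)^+$, every cuspidal datum with
$s=1$ does occur in the cohomology in dimension $b(d)$.

\item[(F2)] (See \S4.2 of \cite{HR}.) Let $\PP$ be a standard parabolic subgroup with
Levi factor $\mathbb M=\prod\GL_{d_i}$. The cohomology for $\Lambda=\PP(k)^+$ in
dimension $j$ is induced from $\bigoplus_wH^{j-\ell(w)}(\mathbb M(k)^+,\check W_w)$.
Here $w$ runs over the Kostant representatives, and $\check W_w$ is the corresponding
constituent of the cohomology of the nilradical. The elements $w$ correspond to the
ordered partitions of all the $h_\tau$ into sets of sizes $d_i$, and $\ell(w)$ is
given by the formula for $\ell$ above.
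\end{itemize}

\subsection{Three lemmas}

\begin{lemma}\label{cuspidal}
Let $x=(\theta\psi_W,\lambda)$ have non-critical slope. Suppose that
$(\theta,\lambda)$ occurs in the Jacquet module of $\Pi(\upi)^{K^\gp}$ for a datum
$\upi$. Then $\upi$ is cuspidal, and is determined by $x$ up to reordering.
\end{lemma}

\begin{proof}
By \cite{MW}, each $\pi_i$ is the Speh representation attached to a string
$\sigma,\sigma|\det|,\dots,\sigma|\det|^{u-1}$ with $\sigma$ cuspidal. Let
$\sigma_1,\sigma_2,\dots$ list the members of all these strings. The sets
$h_\tau(\sigma_j)$ partition $h_\tau$. Let $\varpi_L$ be a uniformizer of $L$, let
$v$ be the valuation with $v(\varpi_L)=1$, and let
$t_i=\mathrm{diag}(\varpi_L,\dots,\varpi_L,1,\dots,1)$ with $i$ entries $\varpi_L$.

If $(\mu_1,\mu_2,\dots)$ is a character in the normalized Jacquet module of
$\sigma_{j,\gp}$, then
\begin{equation}\label{newton}
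\sum_{i'\le i}\Big(v(\mu_{i'}(\varpi_L))+\sum_{\tau|\gp}h_{\tau,i'}(\sigma_j)\Big)\ge0,
\end{equation}
with equality for the last value of $i$. Indeed, the left side is unchanged on
twisting by $|\det|^{1/2}$, so we may assume that $\sigma_j$ is cohomological, with
coefficients dual to highest weights $\psi_\tau$. The left side is then the valuation
of an eigenvalue of the double coset operator of $t_i$ multiplied by
$\prod_{\tau|\gp}\psi_\tau(t_i)$. This operator preserves the integral cohomology,
and so does its inverse when $t_i$ is central.

By the geometric lemma, $\mu=\theta\delta^{-1/2}$ is a shuffle of such characters,
one for each $\sigma_j$. Take any expression of $\mu$ as such a shuffle. Suppose that
$i_j$ of the first $i$ entries come from $\sigma_j$. Let $S_{\tau,i}\subset h_\tau$
be the union over $j$ of the $i_j$ largest elements of $h_\tau(\sigma_j)$. By
(\ref{newton}),
$$
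v(\chi'(t_i))=\sum_{i'\le i}\Big(v(\mu_{i'}(\varpi_L))+\sum_{\tau|\gp}h_{\tau,i'}\Big)
\ge\sum_{\tau|\gp}\Big(\sum_{i'\le i}h_{\tau,i'}-\sum_{a\in S_{\tau,i}}a\Big).
$$
Each term on the right is non-negative, and $v(\chi'(t_d))=0$. So $\chi$ is bounded.
Since the $i$-th simple root is not critical, we must have
$v(\chi'(t_i))<h_{\tau_0,i}-h_{\tau_0,i+1}$. This forces $S_{\tau_0,i}$ to consist of
the $i$ largest elements of $h_{\tau_0}$, for every $i$. Hence
\begin{equation}\label{match}
\mu_i\text{ comes from }\sigma_j\quad\Longleftrightarrow\quad
h_{\tau_0,i}\in h_{\tau_0}(\sigma_j).
\end{equation}

Now consider one $\pi_i$, with string $\sigma,\dots,\sigma|\det|^{u-1}$. The generic
representation $\sigma_\gp$ is induced from twisted Steinberg representations, and
$\pi_{i,\gp}$ is induced from the corresponding local Speh representations
\cite{MW,tadic}. Let $\mathrm{St}$ be one of these twisted Steinberg representations.
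Every character in the Jacquet module of its Speh representation is a shuffle of
those of $\mathrm{St},\dots,\mathrm{St}|\det|^{u-1}$ in which the first entry comes
from $\mathrm{St}$ \cite{KL}. (For example, the trivial representation of $\GL_2$
gives $(|\cdot|^{-1/2},|\cdot|^{1/2})$.) We may therefore write $\mu$ as a shuffle in
which the first entry belonging to $\pi_i$ comes from $\sigma$. But the largest
element of $h_{\tau_0}(\pi_i)$ belongs to $\sigma|\det|^{u-1}$. By (\ref{match}) we
get $u=1$.

Thus $\upi$ is cuspidal. It is determined up to order by $\lambda$, by Theorem 4.4 of
\cite{JS}.
\end{proof}

\begin{lemma}\label{length}
Among the reorderings of a datum, $\deg$ is largest for the dominant ones. A dominant
datum satisfies $\deg\upi\ge b(d)$.
\end{lemma}

\begin{proof}
Unitarity gives $h_{\bar\tau}(\pi_i)=2c_i-h_\tau(\pi_i)$. Suppose $c_i\ge c_j$, and
consider the triples $(\tau,a,a')$ with $a\in h_\tau(\pi_i)$, $a'\in h_\tau(\pi_j)$
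and $\tau$ above a given archimedean place. The involution
$(\tau,a,a')\mapsto(\bar\tau,2c_i-a,2c_j-a')$ takes triples with $a<a'$ to triples
with $a>a'$. So at least half of them have $a>a'$. This proves the first assertion.
The second follows place by place from
$$
\sum_i\binom{d_i}2+\sum_{i<j}d_id_j=\binom d2,\qquad
\sum_i\Big\lfloor\frac{d_i^2}4\Big\rfloor+\sum_{i<j}\Big\lceil\frac{d_id_j}2\Big\rceil
=\frac{d^2+o(o-2)}4\ge\Big\lfloor\frac{d^2}4\Big\rfloor,
$$
where $o$ is the number of odd $d_i$.
\end{proof}

Let $x$ have non-critical slope and be classical in some dimension. Apply to the
spectral sequence (F1) the exact functor which takes the generalized
$(\theta,\lambda)$-eigenspace in the Jacquet module of the $K^\gp$-invariants. By
Lemma \ref{cuspidal} only one summand survives. Hence there are integers $q(x)$ and
$l(x)$ such that, as $T\times\cH$-modules,
\begin{equation}\label{binomial}
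V^n(x)\cong V^{q(x)}(x)^{\oplus\binom{l(x)}{n-q(x)}}\qquad\text{for all }n.
\end{equation}
By Lemma \ref{length}, $q(x)$ is the maximum of $\deg$ over the orderings of the
datum of $x$.

\begin{lemma}\label{constant}
Let $\Xi$ be the set of classical points $y$ of non-critical slope with $q(y)=q$ and
$l(y)\ge l$, and let $Z_{q,l}$ be its Zariski closure. Then every $x\in Z_{q,l}$ of
non-critical slope belongs to $\Xi$.
\end{lemma}

\begin{proof}
By (E3), $x$ is classical in dimensions $q$ and $q+l$. So $q(x)\le q$ and
$q(x)+l(x)\ge q+l$. It remains to show that $q(x)\ge q$.

Order the datum of each $y\in\Xi$ as the \emph{reverse} of a dominant ordering. This
divides $\Xi$ into finitely many parts according to the sequence $(d_1,\dots,d_s)$,
and $x$ lies in the closure of one part. Let $\PP$ be the standard parabolic subgroup
of that type, and put
$$
D=[k:\Q]\sum_{i<j}d_id_j,\qquad b=\sum_ib(d_i).
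$$
For $y$ in this part, the dominant ordering has $\ell=q-b$, so its reverse has
$\ell=D-q+b$. The characters in the Jacquet module of $\Pi(\upi)^{K^\gp}$ do not
depend on the ordering. By (F2) and the last sentence of (F1), $y$ is therefore
classical for $\Lambda=\PP(k)^+$ in dimension $j=D-q+2b$.

We proved (E3) for this $\Lambda$, so the same is true of $x$. Apply (F2), and then
(F1) to each factor $\GL_{d_i}$. We find that $x$ occurs in
$\Pi(\upi^1,\dots,\upi^s)$, where $\upi^i$ is a dominant datum for $\GL_{d_i}$. These
data are cuspidal by Lemma \ref{cuspidal}. If $\ell'$ is the length of the relevant
Kostant representative, it follows that
$$
j\ge\ell'+\sum_i\deg\upi^i.
$$
Now consider the ordering $(\upi^s,\dots,\upi^1)$ of the datum of $x$. Using both
parts of Lemma \ref{length},
$$
q(x)\ge D-\ell'+\sum_i\deg\upi^i\ge D-j+2\sum_i\deg\upi^i\ge D-j+2b=q.
$$
\end{proof}

\subsection{Construction of the sheaf}

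If $q\le n\le q+l$, then $Z_{q,l}$ is a closed subspace of both $E(q,K^\gp)$ and
$E(n,K^\gp)$. Only finitely many of these subspaces are non-empty. Put $e_{q,l}=1$ if
$l=n-q$, and $e_{q,l}=\binom l{n-q}-\binom{l-1}{n-q}\ge0$ if $l>n-q$. Define a
coherent sheaf on $E(n,K^\gp)$ by
$$
\scM=\bigoplus_{q\le n\le q+l}\big(\scM_q|_{Z_{q,l}}\big)^{\oplus e_{q,l}}.
$$
Let $x\in E(n,K^\gp)$ have non-critical slope. By Lemma \ref{constant}, it lies in
$Z_{q,l}$ exactly when $q=q(x)$ and $l\le l(x)$. It is not classical in dimension
$q(x)-1$, so the fibre of $\scM_{q(x)}$ at $x$ is dual to $V^{q(x)}[x]$. The sum of
the $e_{q(x),l}$ over $l\le l(x)$ is $\binom{l(x)}{n-q(x)}$. By (\ref{binomial}), the
fibre of $\scM$ at $x$ is dual to $V^n[x]$.
\qed

\section{Proof of Theorem \ref{dimension}}

For regular $W$, the group $H^n_\cl(K^p,\check W)$ vanishes unless $n=q$ (see
\cite{lischwermer}). For a point $x=(\chi,\lambda)$ and $I\subset\Delta(\chi)$, put
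$$
e^I(x)=\sum_n(-1)^{n-q}\dim H_n(A^I_\chi)_x,\qquad e(x)=e^\emptyset(x).
$$

\emph{Step 1. Deformation.}
Extend the logarithm to a homomorphism from $T$ to its Lie algebra. Let $\Omega$ be a
polydisc about $0$ in the space of $\xi\in\check\gt$ which vanish on the coroots of
$I$, and consider the family $\chi_\xi=\chi\cdot\exp(\xi\circ\log)$. Suppose
$H_\bullet(A^I_\chi)_x\ne0$. After shrinking $\Omega$ we may assume the following:
$\Omega$ is small; $\cU_P$ has a direct factor $\cU'$ whose only point above $0$ is
$x$; and $|U_t|=1$ on $\Max\cU'$ for all $t$.

At a point of $\cU'$ above $\xi$, the $U_t$ act by a character $\eta$ of $T/T_0$, and
$\cH^\sph$ acts by some $\lambda'$. Multiplying $\chi_\xi$ by $\eta$ leaves the
$J$-module unchanged and divides $U_t$ by $\eta(t)$. We therefore identify this point
with $y=(\chi_\xi\eta,\lambda')$. This defines an injective morphism
$\Max\cU'\to\hat T\times\Spec\cH^\sph$.

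Represent the idempotent of $\cU'$ by a chain endomorphism of $P$. Its alternating
trace is a rigid function on $\Omega$ taking finitely many integer values, so it is
constant. Hence
\begin{equation}\label{euler}
e^I(x)=\sum_{y\text{ above }\xi}e^I(y)\qquad(\xi\in\Omega).
\end{equation}

\emph{Step 2. Positivity.}
Suppose that $d\chi$ is the derivative of an algebraic character, and that
$a_\alpha(\chi)>0$ for $\alpha\in I$. Take $\xi=d\psi\in\Omega$, where $\psi$ is
algebraic and $a_\alpha(\psi)$ is a large positive integer for each
$\alpha\notin I$. Such $\xi$ are Zariski dense in $\Omega$. Each $y$ above $\xi$ is
locally algebraic of regular weight. No root outside $I$ is critical for it, because
$|\chi_\xi\eta|=|\chi|$. By Propositions \ref{control} and \ref{classical} we have
$e^I(y)=\dim V^q(y)$. So (\ref{euler}) gives $e^I(x)\ge0$.

\medskip\emph{Step 3. The Weyl group.}
Now let $x=(\theta\psi_W,\lambda)$ be classical with $W$ regular. For $w$ in the
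absolute Weyl group, define $w\cdot x=(w\cdot\chi,\lambda)$ by replacing $\psi_W$
with $w(\psi_W+\rho)-\rho$. Pass to the union over $r$ of the coefficient modules,
which does not change the localized homology. The locally analytic BGG resolution
\cite{jones} is an exact sequence
$$
0\to A^\Delta_\chi\to A_\chi\to\bigoplus_{\ell(w)=1}A_{w\cdot\chi}\to
\bigoplus_{\ell(w)=2}A_{w\cdot\chi}\to\cdots.
$$
(Its maps are differential operators on $N_0$ which do not depend on $\theta$.)
Therefore
\begin{equation}\label{weyl}
\sum_w(-1)^{\ell(w)}e(w\cdot x)=\dim V^q(x)>0.
\end{equation}
Also each $\Theta_\alpha$ is surjective in the union over $r$, since
$\partial_\alpha$ is a nowhere vanishing vector field and can be integrated locally.
If $\ell(s_\alpha w)>\ell(w)$, then
$a_\alpha(w\cdot\chi)=\langle\psi_W+\rho,w^{-1}\check\alpha\rangle-1>0$. Step 2 then
gives
$$
e(w\cdot x)-e(s_\alpha w\cdot x)=e^{\{\alpha\}}(w\cdot x)\ge0.
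$$
By induction on the length, and Step 2 with $I=\emptyset$, we obtain
\begin{equation}\label{monotone}
0\le e(w\cdot x)\le e(x)\qquad\text{for all }w.
\end{equation}
Comparing with (\ref{weyl}), we see that $e(x)>0$.

\medskip\emph{Step 4.}
Apply Steps 1 and 2 to $x$ with $I=\emptyset$. Since $e(x)>0$, there are classical
points of dimension $q$ in $\Max\cU'$ above a Zariski dense subset of $\Omega$. Their
closure is finite over $\Omega$, so it has an irreducible component mapping onto
$\Omega$. This component contains $x$, the only point above $0$, and it maps
injectively to $E(q,K^p)$. Hence some component of $E(q,K^p)$ through $x$ has
dimension at least $\dim\check\gt$. Equality follows from (E2).
\qed

\section{Proof of Theorem \ref{failure}}

Let $K$ be $\Q$ or $\Q(\sqrt{-3})$ as appropriate, and let $\Gamma=\SL_d(\cO_K)$.
There is a single completion $K_p$ of $K$ above $p$, with integers $\cO_p$. For
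trivial $W$, the edge map is the natural map to $\tilde H^n$. Suppose that $c$ is the
restriction to $\Gamma$ of a continuous class of positive degree on $\SL_d(\cO_p)$. A
non-zero multiple of $c$ is integral, and modulo each $p^s$ it vanishes on a
congruence subgroup of $p$-power level. So every product $c\cup c'$ lies in the
kernel of the edge map. As $H^m(\Gamma,E)$ injects into $H^m_\cl$, it suffices to
find a non-zero product of this form in degree $m$.

For $i\ge2$, Huber and Kings \cite{HK} construct continuous $K_p$-valued classes
$c_{2i-1}$ on the groups $\GL_d(\cO_p)$. They show that evaluation of $c_{2i-1}$ on
$K_{2i-1}(\cO_p)$ corresponds, under the Bloch--Kato exponential, to Soul\'e's
regulator. Thus $c_{2i-1}$ is indecomposable in the stable cohomology of $\SL(\cO_K)$
whenever the map
\begin{equation}\label{regulator}
K_{2i-1}(\cO_K)\otimes\Q_p\to H^1(K_p,\Q_p(i))
\end{equation}
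is non-zero. This map is injective if $p$ does not divide the class number of
$K(\zeta_p)$. By a theorem of Schneider, it is in any case injective for all but
finitely many $i$. For both statements see \S1 of \cite{calegari}. By \cite{borel},
its source is one-dimensional if $K=\Q$ and $i\ge3$ is odd, and also if
$K=\Q(\sqrt{-3})$.

(a) Here $K(\zeta_3)=K$ has class number $1$. So $c_3$ spans the stable $H^3$, which
is one-dimensional and is spanned over $\R$ by Borel's invariant form. Let $D$ be a
quaternion division algebra over $K$. The regular representation embeds $\SL_1(D)$ in
$\SL_4$. On the resulting compact hyperbolic $3$-manifolds, Borel's form is a
non-zero multiple of the volume form. Hence $c_3\ne0$ on $\SL_4(\cO_K)$.

(b), (c) The stable cohomology of $\SL(\Z)$ is an exterior algebra on classes
$x_5,x_9,x_{13},\dots$ \cite{borel}. For odd $g\le d$, the subalgebra generated by
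$x_5,\dots,x_{2g-5}$ injects into the cohomology of $\SL_d(\Z)$, by Theorem 1.1 of
\cite{brown}. So for $d\ge6$ the stable cohomology injects in degree $m=d-1$. Write
$m=j+m'$ with $j\equiv1\bmod4$ and $m'\in\{0,5,14,27\}$, and let $c'$ be $1$, $x_5$,
$x_5x_9$ or $x_5x_9x_{13}$ accordingly. If $d=6$ then $j=5$ and $c'=1$. If $d\ge42$
then $j\ge17$, and $j$ tends to infinity with $d$. In cases (b) and (c) the map
(\ref{regulator}) is therefore non-zero for $2i-1=j$, and $c_j\cup c'\ne0$.
\qed

\section{Some Examples}

\subsection{$\GL_3/\Q$}

At a classical point of non-critical slope, $(q(x),l(x))$ equals $(2,1)$ if $x$ is
cuspidal, and $(2,0)$ or $(3,0)$ otherwise. The sheaf on $E(2,K^p)$ may be taken to
be $\scM_2$. The sheaf on $E(3,K^p)$ is
$\scM_2|_{Z_{2,1}}\oplus\scM_3|_{Z_{3,0}}$.

\subsection{$\SL_1(D)$ for a quaternion algebra $D$}

Let $D$ be a quaternion division algebra over a totally real field $K$, split at
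exactly $m\ge1$ real places and at all primes above $p$. Put
$\G=\mathrm{Res}_{K/\Q}\SL_1(D)$. The middle dimension equals the real rank $m$, so
(E1)--(E4) hold there by Corollary \ref{rank}. No information about the congruence
kernel is used. By Theorem \ref{dimension}, every classical point of regular weight
lies on a component of dimension $[K:\Q]$.

\subsection{$\SL_6/\Q$}

Take $n=5$ and $p=3$. The weak Emerton criterion fails by Theorem \ref{failure}, but
(E1)--(E4) hold by Corollary \ref{rank}.

\end{document}
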